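\documentclass{amsart}

\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmintro}{Theorem}
\newtheorem*{Pfaff}{The Pfaffian identity}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}\newtheorem*{example}{Example}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H^2}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\Gamma}
\newcommand{\SI}{\Sigma}
\newcommand{\La}{\Lambda}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Det}{\operatorname{Det}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Onsager's formula in the hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the free energy of the ferromagnetic Ising model on large covers of a graph embedded in a closed, possibly
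non-orientable surface of Euler characteristic $\chi<0$. At high temperature, it is given by Onsager's formula, with the
integral replaced by the Fuglede--Kadison determinant of a Kasteleyn operator. At low temperature, the constant
$\frac12|\chi|\log 2$ must be added. We determine the exact range of each formula; the first one holds precisely down to the
critical temperature. The two ranges are separated by an interval in which the discrepancy is the entropy of a random
homology class.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Fisher's correspondence \cite{Fis} turns the Ising model on a graph in a closed surface $\SI$ into a dimer model in the
same surface. The partition function is therefore a linear combination of $2^{2-\chi(\SI)}$ Pfaffians, indexed by the spin
structures on $\SI$ in the orientable case \cite{CR} and by the $\mathrm{pin}^-$ structures in general \cite{Cim}.
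For the torus and the Klein bottle, four Pfaffians suffice however large the graph is. This is why the free energy of a
periodic Euclidean lattice is the integral of the logarithm of a determinant, as in Onsager's formula \cite{Ons}.

When $\chi(\SI)<0$, the argument breaks down. A cover of degree $d$ requires $2^{2+|\chi(\SI)|d}$ Pfaffians, so their
number and their phases affect the leading order. Nor can one use planar pieces of the universal cover, since their boundary
is comparable to their volume. The Pfaffian method was applied by Lund, Rasetti and Regge \cite{LRR} to lattices invariant
under the modular group, which is virtually free, and by Regge and Zecchina \cite{RZ} to certain finite lattices of higher
genus. For periodic tilings of the hyperbolic plane, there are qualitative results \cite{Wu,HJL,JDKP}, numerical studies
(see \cite{BPR}) and a continuum theory \cite{DF}, but to our knowledge no exact formula for the free energy.

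The aim of this article is to carry out the thermodynamic limit of the Pfaffian formula on all these surfaces.
Let $\SI$ be a closed connected surface with $\chi=\chi(\SI)<0$. Let $\G=(V,E)$ be a graph in $\SI$ whose complement
consists of open discs, with coupling constants $J_e>0$, and let $G$ be its lift to the universal cover $\Hy$.
Let $\G_n\subset\SI_n$ be connected covers of finite degree $d_n$ whose \emph{systole}, the length of a shortest
non-contractible closed path in $\G_n$, tends to infinity. Such covers exist because $\pi_1(\SI)$ is residually finite.
Writing $Z_n(\beta)$ for the Ising partition function of $\G_n$, we wish to compute
\[
f(\beta)=\lim_{n\to\infty}\frac{1}{d_n}\log Z_n(\beta).
\]
The natural analogue of Onsager's expression is
\[
\Phi(\beta)=|V|\log 2+\sum_{e\in E}\log\cosh(\beta J_e)+\frac12\log\Det A ,
\]
where $A$ is the Kasteleyn operator of the Fisher graph of $G$, and $\Det$ the Fuglede--Kadison determinant
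(see Section~\ref{sec:Pf}).

Two thresholds enter the result. The first is the critical point $\beta_c$, above which $G$ is magnetized with plus boundary
conditions. To define the second, endow the dual graph $G^\dagger$ with the Kramers--Wannier dual couplings, given by
$\tanh K^\dagger_e=e^{-2\beta J_e}$. Let $\tau^\dagger_\beta$ be its two-point function with free boundary conditions, and set
\[
\beta_*=\inf\Big\{\beta>0\;\Big|\;\sum_{v\in G^\dagger}\tau^\dagger_\beta(o,v)^2<\infty\Big\}.
\]

\begin{thmintro}
The limit $f(\beta)$ exists and does not depend on the covers. We have $0<\beta_c<\beta_*<\infty$, and
\[
\begin{array}{ll}
f(\beta)=\Phi(\beta)&\text{if }\beta\le\beta_c,\\[3pt]
\Phi(\beta)<f(\beta)<\Phi(\beta)+\frac12|\chi|\log2\quad&\text{if }\beta_c<\beta<\beta_*,\\[3pt]
f(\beta)=\Phi(\beta)+\frac12|\chi|\log2&\text{if }\beta\ge\beta_*.
\end{array}
\]
For every $\beta$, the probability that two independent samples of the high temperature expansion on $\G_n$ have the same
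class in $H_1(\SI_n;\Z_2)$ is
\[
\exp\big(-2d_n(f(\beta)-\Phi(\beta))+o(d_n)\big).
\]
\end{thmintro}

The last statement identifies what the determinant computes at all temperatures: the free energy of two replicas constrained
to be homologous. We stress what is not obtained. For $\beta_c<\beta<\beta_*$, we show that both formulas fail and identify
the missing term, but we have no closed expression for it. The two thresholds are characterized, not evaluated.

The closest earlier work is that of Jiang, Dumer, Kovalev and Pryadko \cite{JDKP}. They compare the full partition function
with its homologically trivial part, and show that the normalized difference of the logarithms is constant at high and at
low temperature, the two constants being $0$ and the homology rank per edge times $\log 2$. They do not use determinants.
Our proof also shows that, in the present setting, the high temperature plateau ends exactly at $\beta_c$.

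Several of our tools are borrowed. Averaging a determinant over signs goes back to Godsil and Gutman \cite{GG}, and the
approximation of spectral measures by finite covers to L\"uck \cite{Luc}; Lyons \cite{Lyo} expressed the entropy of spanning
trees as a determinant of the same type. The existence of $f$ is proved with an argument of Dembo and Montanari \cite{DM}.
Lemma~\ref{lemma:sprinkle} combines the random barriers of Gou\"ezel and Lalley \cite{GL} with an inequality of Grimmett and
Piza \cite{GP}.

\medskip

The article proceeds as follows. Section~\ref{sec:even} splits the high temperature expansion into homology classes.
In Section~\ref{sec:Pf}, we average the Pfaffian formula over all $\mathrm{pin}^-$ structures and compute the limit.
Section~\ref{sec:trivial}, which contains the main work, decides when this average is dominated by the trivial class.
The theorem is deduced in Section~\ref{sec:proof}.

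\section{Cycles and their homology classes}
\label{sec:even}

\subsection{Notation}

All chains have coefficients in $\Z_2$, and are identified with sets of cells. We write $P\sim P'$ if $P+P'$ is the boundary
of a set of faces. The set of faces of $\G$ is denoted by $F$, and we put $\kappa=|\chi|\log 2$, so that
$|H_1(\SI_n;\Z_2)|=4e^{\kappa d_n}$.

We work with general weights $x_e=\tanh K_e\in(0,1)$, lifted to $\G_n$ and to $G$, and set $x^P=\prod_{e\in P}x_e$.
The notation $x'<x$ means that $x'_e<x_e$ for all $e$. For a 1-chain $c$ and a set of vertices $U$ of $\G_n$, let
\[
W_n[c]=\sum_{P\sim c}x^P,\qquad Y_n(U)=\sum_{P\sim P',\ \partial P=U}x^Px^{P'}.
\]
If $c$ is a cycle of class $\alpha$, we write $W_{n,\alpha}=W_n[c]$. Finally, set
\[
W_n=\sum_\alpha W_{n,\alpha},\qquad Y_n=Y_n(\emptyset)=\sum_\alpha W_{n,\alpha}^2 .
\]
On any finite graph with $N$ vertices and real weights $y$, the high temperature expansion reads
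\begin{equation}
\label{equ:ht}
\sum_{\partial P=U}y^P=2^{-N}\sum_{\sigma}\sigma_U\prod_e(1+y_e\sigma_e),
\end{equation}
where $\sigma_U=\prod_{v\in U}\sigma_v$ and $\sigma_e=\sigma_u\sigma_v$ for $e=uv$. In particular,
\begin{equation}
\label{equ:ZW}
Z_n=\Big(2^{|V|}\prod_{e\in E}\cosh K_e\Big)^{d_n}\,W_n .
\end{equation}
We denote by $\tau_\La$ the two-point function of a finite graph $\La$, and by $\tau=\tau_x$ its increasing limit as $\La$
exhausts $G$. We shall freely use the Griffiths and FKG inequalities and the basic theory of the random-cluster model
\cite{Gri}.

\subsection{Three properties of the sectors}

Throughout the paper, $\E_\varphi$ is the average over all cocycles $\varphi\in Z^1(\SI_n;\Z_2)$. For any chain $c$, the
average $\E_\varphi(-1)^{\varphi(c)}$ equals $1$ if $c\sim0$, and $0$ otherwise.

\begin{lemma}
\label{lemma:sources}
For every $U$, we have $Y_n(U)\le Y_n$.
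\end{lemma}
\begin{proof}
We have $Y_n(U)=\E_\varphi\big(\sum_{\partial P=U}(-1)^{\varphi(P)}x^P\big)^2$. Apply (\ref{equ:ht}) with
$y_e=(-1)^{\varphi(e)}x_e$. The product there is non-negative, so the absolute value of the sum is largest for $U=\emptyset$.
\end{proof}

\begin{lemma}
\label{lemma:FK}
For every chain $c$, we have $W_n[c]\le W_{n,0}$. Moreover, let $\La_1,\dots,\La_N$ be subgraphs of $\G_n$ all of whose
cycles are null-homologous, and let $c_j$ be a path in $\La_j$ from $u_j$ to $v_j$. Then
\[
W_n[c_1+\dots+c_N]\ge W_{n,0}\prod_j\tau_{\La_j}(u_j,v_j).
\]
\end{lemma}
\begin{proof}
For a set of edges $\omega$, let $B(\omega)$ be the vector space of null-homologous cycles contained in $\omega$. Let $\phi$
be the probability measure proportional to
\[
|B(\omega)|\prod_{e\in\omega}x_e\prod_{e\notin\omega}(1-x_e).
\]
The number $x^P$ is the probability that $P\subset\omega$ when edges are kept independently with probabilities $x_e$. The set
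$\{P\subset\omega\mid P\sim c\}$ is empty or a coset of $B(\omega)$. Hence
\[
W_n[c]=W_{n,0}\;\phi(\omega\text{ contains some }P\sim c),
\]
which gives the first claim.

Since $B(\omega)\cap B(\omega')=B(\omega\cap\omega')$ and $B(\omega)+B(\omega')\subset B(\omega\cup\omega')$, the measure
$\phi$ satisfies the FKG lattice condition. Conditioned on $\omega\subset\La_j$, it is the free random-cluster measure of
$\La_j$ with $q=2$ and $p_e=2x_e/(1+x_e)$. So the event that $\omega\cap\La_j$ joins $u_j$ to $v_j$ has probability at least
$\tau_{\La_j}(u_j,v_j)$. These events are increasing, and if they all occur, then $\omega$ contains a chain
$P\sim\sum_jc_j$. We conclude by the FKG inequality.
\end{proof}

A dagger will refer to the dual graph, with weights $x^\dagger_e=(1-x_e)/(1+x_e)=e^{-2K_e}$.

\begin{lemma}
\label{lemma:dual}
We have $\;|H_1(\SI_n;\Z_2)|\,Y_n/W_n^2=Y_n^\dagger/(W^\dagger_{n,0})^2$.
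\end{lemma}
\begin{proof}
A cocycle $\varphi$ is a cycle of the dual graph. As $\sigma$ varies, the set of edges where
$(-1)^{\varphi(e)}\sigma_e=-1$ runs twice through the homology class of this cycle. So (\ref{equ:ht}) gives
\[
\sum_\alpha(-1)^{\varphi(\alpha)}W_{n,\alpha}=C_n\,W^\dagger_{n,[\varphi]},
\]
with $C_n$ independent of $\varphi$. Now use Parseval's identity and the case $\varphi=0$.
\end{proof}

\subsection{Growth rates}

Set
\[
w=\lim\frac{\log W_n}{d_n},\qquad w_0=\lim\frac{\log W_{n,0}}{d_n},\qquad a=\lim\frac{\log Y_n}{2d_n}.
\]
The existence of $w$ and $w_0$ is proved below, and that of $a$ in Theorem~\ref{thm:det}. Before the limit, the partial
derivatives of these three quantities in $\log x_e$ lie in $[0,1]$. The limits are therefore continuous in $x$, and extend to
weights in $(0,1]$. By Lemma~\ref{lemma:FK}, $W_{n,0}^2\le Y_n\le W_{n,0}W_n$. Together with the Cauchy--Schwarz inequality and
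Lemma~\ref{lemma:dual}, this gives
\begin{equation}
\label{equ:ineq}
w_0\le a\le\frac{w+w_0}{2}\le w,\qquad a+\frac\kappa2-w=a^\dagger-w_0^\dagger\ge0 .
\end{equation}
Let $\langle\cdot\rangle^+$ and $\langle\cdot\rangle^{\mathrm f}$ denote the plus and free states on $G$.

\begin{proposition}
\label{prop:limits}
The limits $w$ and $w_0$ exist, do not depend on the covers, and tend to $0$ as $x\to0$. Along any $C^1$ path of weights,
they are the integrals of
\[
dw=\sum_{e\in E}\big(\langle\sigma_e\rangle^+-x_e\big)\,dK_e,\qquad
dw_0=\sum_{e\in E}\big(\langle\sigma_e\rangle^{\mathrm f}-x_e\big)\,dK_e .
\]
\end{proposition}
\begin{proof}
Add a magnetic field $h>0$. We first check that the free and plus states on $G$ then coincide. Let $m_r(H)$ be the
magnetization at the centre of a ball of radius $r$, with field $H$ on the sphere of radius $r$ and $h$ inside. By Griffiths'
inequalities, $m_r(0)\ge m_{r-1}(h)$, and the magnetization in the plus state is at most $m_r(h+C)$ for a constant $C$. By the
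GHS inequality \cite{GHS}, $m_r$ is concave on $[0,\infty)$, so
\[
m_r(h+C)-m_r(h)\le\frac Ch\big(m_r(h)-m_{r-1}(h)\big).
\]
The right-hand side tends to $0$, as $m_r(h)$ increases to the magnetization in the free state. The two states are
stochastically ordered and have the same magnetizations, so they are equal.

The expectation of $\sigma_e$ on $\G_n$ lies between its free and plus values in a ball, which for large $n$ is a ball of $G$.
It thus converges to $\langle\sigma_e\rangle^+_h$, uniformly in the lift of $e$. Integrating from $K=0$ shows that
$d_n^{-1}\log Z_n$ converges for $h>0$, with differential $\sum_e\langle\sigma_e\rangle^+_h\,dK_e$. The field changes
$d_n^{-1}\log Z_n$ by at most $h|V|$, and $\langle\sigma_e\rangle_h^+$ decreases to $\langle\sigma_e\rangle^+$ as $h\to0$.
By (\ref{equ:ZW}), the statement on $w$ follows.

Next, $2W_{n,0}$ is the sum over spin configurations on the faces of $x^P$, where $P$ is the set of domain walls. The first
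part, applied to the dual graph, shows that $w_0$ exists and that $dw_0=\sum_eu_e\,d\log x_e$. Here $u_e$ is the probability
that $e$ is a domain wall in the dual plus state. Exhaust $G$ by finite connected subgraphs $\La$ containing all the edges they
enclose. With plus spins on the faces not enclosed by $\La$, the domain walls form a cycle $P$ of $\La$ with law proportional
to $x^P$. Hence, by (\ref{equ:ht}),
\begin{equation}
\label{equ:u}
u_e=\lim_\La\mathrm{Prob}_\La(e\in P)=\frac{x_e(\langle\sigma_e\rangle^{\mathrm f}-x_e)}{1-x_e^2},
\end{equation}
as required. Finally, $0\le w_0\le w\le\sum_e\log(1+x_e)$.
\end{proof}

\section{The Pfaffian formula on large covers}
\label{sec:Pf}

\subsection{The Kasteleyn operator}

Replace each vertex of degree greater than 3 by a small trivalent tree whose edges have weight $1$. This changes neither the
sums $W_{n,\alpha}$ nor the spin correlations. So in this section and in Section~\ref{sub:direct}, we assume that all degrees
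are at most 3, and allow $x_e\in(0,1]$.

The vertices of the \emph{Fisher graph} $X\subset\SI$ are the half-edges of $\G$. The two halves $h,\bar h$ of an edge are
joined by a \emph{long} edge of weight $1$. Two half-edges of $e$ and $e'$ at the same vertex are joined by a \emph{short} edge
of weight $\sqrt{x_ex_{e'}}$. We write $v(h)$ for the vertex of $h$, and $D_0$ for the dimer configuration made of all long
edges. The same construction applies to $\G_n$, giving $X_n$, and to subgraphs of $G$.

\begin{lemma}
\label{lemma:Fisher}
Let $S$ be a set of half-edges of a finite graph, and let $U$ be the sum of the vertices $v(\bar h)$ over all $h\in S$ with
$\bar h\notin S$. There is an injection $D\mapsto P(D)$ from the dimer configurations of the Fisher graph deprived of $S$ to
the chains with boundary $U$, such that $D$ has weight at most $x^{P(D)}$. The long edges of $D+D'$ are those of $P(D)+P(D')$.
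For $S=\emptyset$, this is a weight-preserving bijection onto the set of cycles.
\end{lemma}
\begin{proof}
Let $P(D)$ consist of the edges that have no half in $S$ and whose long edge is not in $D$. The half-edges covered by short
dimers are the halves of the edges of $P(D)$, and the $\bar h\notin S$ with $h\in S$. Their number at each vertex is $0$ or
$2$. So they determine $D$, and $\partial P(D)=U$. The other claims are immediate, as $x_e\le1$.
\end{proof}

We use the following result of Cimasoni \cite[Theorem 4.3 and proof of Theorem 6.1]{Cim}.

\begin{Pfaff}
Let $X$ be the 1-skeleton of a cellular decomposition of a closed connected surface, with a dimer configuration $D_0$. One can
assign phases in $\{\pm1,\pm i\}$ to the oriented edges, opposite for opposite orientations, so that for all edge weights, the
resulting skew-symmetric adjacency matrix has Pfaffian
\begin{equation}
\label{equ:Pf}
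\zeta\sum_{\alpha}i^{-q(\alpha)}Z_\alpha .
\end{equation}
Here $Z_\alpha$ is the total weight of the dimer configurations $D$ with $[D+D_0]=\alpha$ in the homology modulo 2. The
unimodular constant $\zeta$ and the $\Z_4$-valued function $q$ do not depend on the weights.
\end{Pfaff}

The phases come from a Kasteleyn orientation and a cocycle representing the first Stiefel--Whitney class. Both are subject to
conditions on single faces, so they lift to covers. Fix such phases on the Fisher graph $X$. Let $A_n$ be the resulting matrix
for $X_n$, and $A$ the resulting bounded operator on $\ell^2$ of the half-edges of $G$. It commutes with $\pi_1(\SI)$.
For any such operator $T$, let $\tr T$ be the sum of the diagonal entries over a fundamental domain. The
\emph{Fuglede--Kadison determinant} \cite{FK} of $A$ is given by
\[
\log\Det A=\lim_{\delta\to0}\ \frac12\tr\log(\delta^2+A^*A).
\]

\subsection{The limit}

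\begin{theorem}
\label{thm:det}
The limit $a$ exists, and $2a=\log\Det A$. More precisely, for all $\delta>0$,
\begin{equation}
\label{equ:delta}
2a\le\frac12\tr\log(\delta^2+A^*A)\le2a+2|E|\log(1+\delta).
\end{equation}
\end{theorem}
\begin{proof}
For a cocycle $\varphi$, let $A_n^\varphi$ be obtained from $A_n$ by multiplying the weight of each long edge $e$ by
$(-1)^{\varphi(e)}$. These are the matrices attached to the various $\mathrm{pin}^-$ structures. By (\ref{equ:Pf}) and
Lemma~\ref{lemma:Fisher},
\[
\E_\varphi|\Pf A_n^\varphi|^2=\E_\varphi\Big|\sum_\alpha(-1)^{\varphi(\alpha)}i^{-q(\alpha)}W_{n,\alpha}\Big|^2=Y_n .
\]
Now delete the rows and columns in an even set $S$. The Pfaffian of the remaining matrix $A^\varphi_n\setminus S$ is a sum
over the dimer configurations of $X_n\setminus S$. In the average of its squared modulus, only the pairs with
$P(D)\sim P(D')$ survive. Lemmas~\ref{lemma:Fisher} and~\ref{lemma:sources} give
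\[
\E_\varphi|\Pf(A_n^\varphi\setminus S)|^2\le Y_n(U)\le Y_n .
\]

Any complex skew-symmetric matrix $M$ of even size satisfies
\[
\sum_{S}\delta^{|S|}\,|\Pf(M\setminus S)|^2=\det(\delta^2+M^*M)^{1/2}.
\]
Indeed, the Pfaffians are the coordinates of $\exp(\sum_{j<k}M_{jk}\,e_j\wedge e_k)$ in the exterior algebra. So both sides
are invariant under $M\mapsto QMQ^T$ with $Q$ unitary, and we may assume that $M$ is a sum of $2\times2$ blocks, for which the
identity is clear. As $X_n$ has $2|E|d_n$ vertices, we obtain
\begin{equation}
\label{equ:sandwich}
Y_n\le\E_\varphi\det\big(\delta^2+(A_n^\varphi)^*A_n^\varphi\big)^{1/2}\le(1+\delta)^{2|E|d_n}\,Y_n .
\end{equation}

A closed walk in $X_n$ shorter than the systole lifts to the universal cover, and $\varphi$ vanishes on it. Hence, for a fixed
polynomial $p$ and large $n$, the trace of $p((A_n^\varphi)^*A_n^\varphi)$ equals $d_n\tr p(A^*A)$ for all $\varphi$. These
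operators are uniformly bounded. Approximating $s\mapsto\log(\delta^2+s)$ by polynomials, we see that $d_n^{-1}$ times the
logarithm of the middle term of (\ref{equ:sandwich}) tends to $\frac12\tr\log(\delta^2+A^*A)$. Letting $\delta\to0$ shows that
$a$ exists, and (\ref{equ:delta}) follows.
\end{proof}

In particular, $\Det A$ does not depend on the choices made. By (\ref{equ:delta}), it can be computed to any prescribed accuracy
from the walks in a finite ball of $G$.

\section{Dominance of the trivial class}
\label{sec:trivial}

We now decide when $a=w_0$, that is, when the sum $\sum_\alpha W_{n,\alpha}^2$ has the growth rate of its term $\alpha=0$.
Fix a vertex $o$ of $G$, and set
\[
\mathcal B(x)=\sum_{v\in G}\tau_x(o,v)^2 .
\]
By Griffiths' inequalities, $\mathcal B$ is non-decreasing in $x$, and its finiteness does not depend on $o$.

\begin{theorem}
\label{thm:trivial}
Let $x\in(0,1)^E$. If $\mathcal B(x)<\infty$, then $a(x)=w_0(x)$. Conversely, if $a(x)=w_0(x)$, then $\mathcal B(x')<\infty$ for
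all $x'<x$.
\end{theorem}

The first statement is proved in Section~\ref{sub:direct}. The second follows at once from Lemmas~\ref{lemma:plant}
and~\ref{lemma:sprinkle}.

\subsection{Inverting the Kasteleyn operator}
\label{sub:direct}

Assume that $\mathcal B(x)<\infty$. For $0<t<1$, the Kasteleyn operator with weights $tx$ is $A=A_0+tA_1$, where $A_0$ is the
unitary operator given by the long edges.

Let $\La$ be a finite subgraph of $G$, and $A_\La$ the restriction of $A$ to its half-edges. For large $n$, the graph $\La$
embeds in $\G_n$ with all its cycles null-homologous. Apply (\ref{equ:Pf}) to $X_n$, giving weight zero to the short edges that
are not in the Fisher graph of $\La$. This shows that all dimer configurations contribute to $\Pf A_\La$ with the same phase.
Therefore $A_\La$ is invertible and, for a half-edge $h$ of $e$,
\begin{equation}
\label{equ:local}
(tA_1A_\La^{-1})(h,h)=\mathrm{Prob}_\La(e\in P),
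\end{equation}
both sides being the probability that $h$ is covered by a short dimer. Furthermore, $|A_\La^{-1}(h',h)|$ equals
$|\Pf(A_\La\setminus\{h,h'\})|/|\Pf A_\La|$. By Lemma~\ref{lemma:Fisher} and (\ref{equ:ht}), this is at most $1$, and
\begin{equation}
\label{equ:bound}
|A_\La^{-1}(h',h)|\le\tau_x\big(v(\bar h),v(\bar h')\big)\qquad\text{if }h'\neq\bar h .
\end{equation}
Let $R$ be an entrywise limit of $A_\La^{-1}$ along an exhaustion of $G$. Its columns $R_h$ lie in $\ell^2$, with norm bounded
independently of $t$, and $AR_h=\mathbf 1_h$. So $A$ has dense range, and $A^*$ is injective. Since $A^*=-\bar A$, the operator
$A$ is injective too. By the spectral theorem,
\[
(\delta^2+A^*A)^{-1}A^*\mathbf 1_h=(\delta^2+A^*A)^{-1}A^*A\,R_h
\]
has norm at most $\|R_h\|$, and tends to $R_h$ as $\delta\to0$. Consequently,
\[
\frac{d}{dt}\,\frac14\tr\log(\delta^2+A^*A)=\frac12\operatorname{Re}\tr\big(A_1(\delta^2+A^*A)^{-1}A^*\big)
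\]
is bounded uniformly in $t$ and $\delta$. By (\ref{equ:local}) and (\ref{equ:u}), it converges to $t^{-1}\sum_eu_e(tx)$.
Integrating over $t$, and using Theorem~\ref{thm:det} and Proposition~\ref{prop:limits}, we get
\[
a(x)=\int_0^1\sum_{e\in E}u_e(tx)\,\frac{dt}{t}=w_0(x).
\]
This proves the first half of Theorem~\ref{thm:trivial}.

\subsection{Producing many homology classes}

We return to a general graph $\G$ and to weights in $(0,1)$. To bound $Y_n$ from below, we shall join a fixed set of sources by
paths in many pairwise non-homologous ways. The following lemma lets us read the paths off their homology class. Constants
depend only on $\G$.

\begin{lemma}
\label{lemma:spine}
For every $\ell\ge2$, there is an integer $L\le C\log\ell$ such that the following holds for large $n$. There is a linear map
$\rho$ on the 1-chains of $\G_n$ such that
\begin{enumerate}
\item[(i)] $\rho(c)\sim c$ for all $c$, and $c\sim c'$ implies $\rho(c)=\rho(c')$;
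\item[(ii)] for all but at most $d_n/4\ell$ edges $e$, the chain $\rho(e)$ lies within distance $L$ of $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given a spanning tree $T$ of the dual graph, each chain $c$ is equivalent to a unique chain $\rho(c)$ that does not cross $T$.
Indeed, if $e$ crosses $T$, we add to it the boundary of the faces in one component of $T\setminus e^\dagger$. Uniqueness holds
because the boundary of a proper non-empty set of faces crosses $T$. This gives (i), and it remains to choose $T$.

Take a maximal set of faces at mutual dual distance greater than $2k$, and call them roots. The balls of radius $k$ around the
roots are disjoint, and for large $n$ they are balls of $G^\dagger$. As $G^\dagger$ has exponential growth, there are at most
$Ce^{-ck}d_n$ roots. Take a spanning forest of shortest paths to the set of roots; its depth is at most $2k$. Complete it to a
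spanning tree $T$, adding fewer edges than there are roots.

Call \emph{bad} the added edges, and the edges of the forest paths from their endpoints to the roots. There are at most
$(4k+1)Ce^{-ck}d_n$ bad edges, which is at most $d_n/4\ell$ for a suitable $k\le C\log\ell$. If $e^\dagger\in T$ is not bad, then
its descendants in the forest form a component of $T\setminus e^\dagger$. They lie within dual distance $2k$ of $e^\dagger$, so
$\rho(e)$ lies within distance $Ck$ of $e$. If $e^\dagger\notin T$, then $\rho(e)=e$.
\end{proof}

\begin{lemma}
\label{lemma:plant}
If $a(x)=w_0(x)$, then for every vertex $o$ of $G$ and every $\ell\ge2$,
\begin{equation}
\label{equ:poly}
\sum_{v:\ d(o,v)\le\ell}\tau_x(o,v)^2\le C\ell^{\,C}.
\end{equation}
\end{lemma}
\begin{proof}
Fix $r\ge\ell$, let $\La$ be the ball of radius $r$ around $o$, and set
\[
s=\sum_{0<d(o,v)\le\ell}\tau_\La(o,v)^2 .
\]
For each $v$ in this sum, fix a shortest path from $o$ to $v$. Its projection to $\G$ has $d_n$ lifts in $\G_n$. We call them
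\emph{arcs of type $v$}, and give them the weight $\tau_\La(o,v)^2$. For large $n$, each arc lies in an embedded copy of $\La$
whose cycles are null-homologous, and an arc is determined by its ordered pair of endpoints.

Each edge of $\G_n$ lies on at most $\ell$ arcs of type $v$, and each vertex on at most $\ell+1$. So at least $3d_n/4$ arcs of
type $v$ avoid the exceptional edges of Lemma~\ref{lemma:spine}; call them \emph{good}. Also, at most
\[
M=(\ell+1)^2\Delta^{2L+1}\le C\ell^{\,C}
\]
arcs of type $v$ come within distance $2L$ of a given arc, where $\Delta\ge2$ bounds the degrees.

Set $N=\lfloor d_n/4M\rfloor$. Consider the sequences $(c_1,\dots,c_N)$ of good arcs at mutual distance greater than $2L$,
weighted by the product of the weights of their arcs. When they are built one arc at a time, at least $d_n/2$ arcs of each type
are available at each step. So their total weight is at least $(d_ns/2)^N$.

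Such a sequence determines a set $U$ of $2N$ endpoints and a pairing of $U$. Each pairing arises from at most $2^NN!$ sequences.
The chains $\rho(c_j)$ are vertex-disjoint, and $\rho(c_j)$ connects the two endpoints of $c_j$, since it has the same boundary.
The pairing is therefore given by the connected components of $\rho(\sum_jc_j)$. By Lemma~\ref{lemma:spine}(i), different
pairings of $U$ give inequivalent chains. By Lemma~\ref{lemma:FK}, $W_n[\sum_jc_j]^2$ is at least $W_{n,0}^2$ times the weight of
the sequence. Summing over all $U$ of size $2N$, we get
\[
\sum_UY_n(U)\ge W_{n,0}^2\,\frac{(d_ns/4)^N}{N!}.
\]
There are at most $(|V|d_n)^{2N}/(2N)!$ such sets, and $(2N)!/N!\ge N^N$. Lemma~\ref{lemma:sources} now yields
\[
\frac{Y_n}{W_{n,0}^2}\ge\Big(\frac{sN}{4|V|^2d_n}\Big)^N,\qquad\text{hence}\qquad
2(a-w_0)\ge\frac1{4M}\log\frac{s}{16|V|^2M}.
\]
If $a=w_0$, then $s\le16|V|^2M$. It remains to let $r\to\infty$.
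\end{proof}

\subsection{From polynomial growth to summability}

\begin{lemma}
\label{lemma:sprinkle}
Assume that (\ref{equ:poly}) holds for all $o$ and $\ell$. Then, for each $x'<x$, there are $c,C>0$ such that
$\tau_{x'}(u,v)\le Ce^{-c\,d(u,v)}\,\tau_x(u,v)$ for all $u,v$.
\end{lemma}
\begin{proof}
Let $\phi$ be the free random-cluster measure on $G$ associated with $x$, so that $\tau_x(u,v)=\phi(u\leftrightarrow v)$. Fix a
hyperbolic metric on $\SI$, and write $\dist$ for the distance in $\Hy$. The graph $G$ is quasi-isometric to $\Hy$, and its
edges have diameter at most some constant $b$.

\emph{Step 1: barriers.} Let $z\in\Hy$ and $r\ge2$. For a geodesic ray $\gamma$ issuing from $z$, let $V(\gamma)$ be the set of
vertices within distance $b$ of $\gamma$ and at distance at least $r$ from $z$. Choose two rays $\gamma,\gamma'$ independently,
with directions uniform in two given intervals of length $\pi/8$. The set $V_j$ of vertices with $j\le\dist(z,\cdot)<j+1$ has at
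most $Ce^j$ elements, each of which lies in $V(\gamma)$ with probability at most $Ce^{-j}$, and likewise for $\gamma'$. For
$i\le j$ and $v\in V_i$, the Cauchy--Schwarz inequality and (\ref{equ:poly}) give
$\sum_{v'\in V_j}\tau_x(v,v')\le Cj^{\,C}e^{j/2}$. Hence
\[
\E\sum_{v\in V(\gamma)}\sum_{v'\in V(\gamma')}\tau_x(v,v')\le C\sum_{j\ge r-1}j^{\,C+1}e^{-j/2}.
\]
Fix $r$ so that the right-hand side is less than $1/4$. For any $z$ and any two intervals, we can then find rays with
$\phi(V(\gamma)\leftrightarrow V(\gamma'))\le1/4$.

\emph{Step 2: closed edges on a path.} Let $H$ be the least number of closed edges on a path from $u$ to $v$. We claim that
\begin{equation}
\label{equ:H}
\phi(H)\ge c\,d(u,v)-C .
\end{equation}
For $z$ on the geodesic segment $[u,v]$, let $Q_z$ be the union of the closed disc of radius $r+b$ around $z$ and of the two
sectors of half-angle $\pi/4$ around the normals to $[u,v]$ at $z$. The orthogonal projection of $Q_z$ onto the line through $u$
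and $v$ lies within a fixed distance $r'\ge r+b$ of $z$. Choose points $z$ on $[u,v]$ at distance at least $3r'$ from each other
and from $u$ and $v$. We can choose at least $c\,d(u,v)-C$ of them, and no edge meets two of the sets $Q_z$.

In each of the two sectors of $Q_z$, take rays $\gamma,\gamma'$ as in Step~1, one on each side of the normal. Consider the event
that all edges meeting the disc are closed, and that $V(\gamma)\not\leftrightarrow V(\gamma')$ for both pairs. By the FKG
inequality, its probability is at least a constant $c_0>0$. A path from $u$ to $v$ either meets the disc, or crosses the region
between the two rays of one pair. In the second case, it contains a subpath from $V(\gamma)$ to $V(\gamma')$ whose edges all
meet $Q_z$. So on this event, every path from $u$ to $v$ has a closed edge meeting $Q_z$. Summing over $z$ gives (\ref{equ:H}).

\emph{Step 3: lowering the weights.} Let $\La$ be a finite connected subgraph containing $u$ and $v$. Let $H_\La\ge H$ be defined
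with paths in $\La$, and let $\mathcal A=\{H_\La=0\}$. Interpolate linearly between $x'$ and $x$ in the parameters
$\log(x_e/(1-x_e))$, whose derivatives are then at least some $\eta>0$. Let $\phi_t$, $0\le t\le1$, be the corresponding free
measures on $\La$. Each edge is positively correlated with $\mathcal A$, and the function $|\omega|+H_\La$ is increasing. So the
FKG inequality gives
\[
\frac{d}{dt}\phi_t(\mathcal A)\ge\eta\Cov(|\omega|,\mathbf 1_{\mathcal A})\ge-\eta\Cov(H_\La,\mathbf 1_{\mathcal A})
=\eta\,\phi_t(H_\La)\,\phi_t(\mathcal A).
\]
Since $H$ is decreasing and $\phi$ dominates $\phi_t$, we have $\phi_t(H_\La)\ge\phi(H)$. Integrating and letting $\La$ exhaust
$G$, we obtain $\tau_{x'}(u,v)\le e^{-\eta\phi(H)}\tau_x(u,v)$. We conclude by (\ref{equ:H}).
\end{proof}

\section{The free energy}
\label{sec:proof}

\begin{proof}[Proof of the main theorem]
Take $x_e=\tanh(\beta J_e)$. By (\ref{equ:ZW}), Proposition~\ref{prop:limits} and Theorem~\ref{thm:det}, the limit $f$ exists,
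does not depend on the covers, and
\[
f-\Phi=w-a .
\]
The probability that two independent cycles are homologous is $Y_n/W_n^2$, which gives the last statement. By (\ref{equ:ineq}),
the continuous function $f-\Phi$ takes its values in $[0,\kappa/2]$. We must determine where it reaches each endpoint.

By (\ref{equ:ineq}), $f-\Phi=\kappa/2$ if and only if $a^\dagger=w_0^\dagger$. The dual weights $e^{-2\beta J_e}$ are strictly
decreasing in $\beta$. Apply Theorem~\ref{thm:trivial} to the dual graph. The equality $a^\dagger=w_0^\dagger$ holds for
$\beta>\beta_*$, hence at $\beta_*$ by continuity, and it fails for $\beta<\beta_*$.

Again by (\ref{equ:ineq}), $f=\Phi$ if and only if $w=w_0$, and in this case $a=w_0$. By Proposition~\ref{prop:limits},
\[
(w-w_0)(\beta)=\int_0^\beta\sum_{e\in E}J_e\big(\langle\sigma_e\rangle^+_{\beta'}-\langle\sigma_e\rangle^{\mathrm f}_{\beta'}\big)\,d\beta',
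\]
with a non-negative integrand. Below $\beta_c$, the Gibbs state is unique, so $w=w_0$ for $\beta\le\beta_c$.

Suppose that $w=w_0$ at some $\beta>\beta_c$. Then there is a $\beta'\in(\beta_c,\beta)$ at which
$\langle\sigma_e\rangle^+=\langle\sigma_e\rangle^{\mathrm f}$ for all $e$. Lebowitz's inequality \cite{Leb} states that, for
$e=uv$,
\[
\langle\sigma_e\rangle^+-\langle\sigma_e\rangle^{\mathrm f}\ge
\big|\langle\sigma_o\sigma_u\rangle^+\langle\sigma_o\sigma_v\rangle^{\mathrm f}
-\langle\sigma_o\sigma_u\rangle^{\mathrm f}\langle\sigma_o\sigma_v\rangle^+\big|.
\]
At $\beta'$, the ratio $\langle\sigma_o\sigma_v\rangle^+/\langle\sigma_o\sigma_v\rangle^{\mathrm f}$ is thus independent of $v$,
hence equal to $1$. So $\tau(o,v)\ge\langle\sigma_o\rangle^+\langle\sigma_v\rangle^+$ is bounded away from zero, and
$\mathcal B=\infty$ at $\beta'$. Since $a=w_0$ at $\beta$, this contradicts Theorem~\ref{thm:trivial}.

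Finally, the usual bound on correlations by self-avoiding paths gives $\beta_c>0$ and $\beta_*<\infty$. Since $f-\Phi$ vanishes
up to $\beta_c$ and equals $\kappa/2>0$ from $\beta_*$ on, we have $\beta_c<\beta_*$.
\end{proof}

\begin{remark}
The function $f$ is real-analytic on $(0,\beta_c)$ and on $(\beta_*,\infty)$. Indeed, for $\beta<\beta_c$,
Lemmas~\ref{lemma:plant} and~\ref{lemma:sprinkle} show that $\sum_ve^{c\,d(o,v)}\tau(o,v)^2<\infty$ for some $c>0$. By
(\ref{equ:bound}), the columns of the inverse $R$ satisfy the same estimate, and $R$ is invariant because $A$ is injective.
On a hyperbolic group, convolution by a function that is square-summable against every polynomial weight is bounded on $\ell^2$
\cite{dlH}. So $A$ is invertible, and $a=\frac14\tr\log A^*A$ is analytic. For $\beta>\beta_*$, the same argument applies to
$a^\dagger=w_0^\dagger$, which differs from $w$ by an elementary function by the proof of Lemma~\ref{lemma:dual}.
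\end{remark}

\begin{example}
Let $\SI$ be obtained from a hexagon by the word $a^2b^2c^2$, and let $\G$ be the image of its boundary, with all couplings equal
to $1$. Then $\chi=-1$, and $G$ is the tiling of $\Hy$ by hexagons meeting six at each vertex. The theorem gives
\[
f(\beta)=\log2+3\log\cosh\beta+\frac12\log\Det A+
\begin{cases}
0&\text{if }\beta\le\beta_c,\\
\frac12\log2&\text{if }\beta\ge\beta_*.
\end{cases}
\]
Counting self-avoiding paths shows that the first range contains all $\beta$ with $\tanh\beta<1/5$, and the second all $\beta$
with $e^{-2\beta}<1/5$. The constant can be checked at zero temperature. For $x=1$, each of the $2^{d_n+2}$ homology classes
contains $2^{d_n-1}$ cycles, so $\Det A=8$ by Theorem~\ref{thm:det}. As $\beta\to\infty$, the formula becomes
\[
f(\beta)=3\beta+\Big(1-3+\frac32+\frac12\Big)\log2+o(1)=3\beta+o(1),
\]
which is the contribution of the ground states.
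\end{example}

\end{document}
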